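\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\title{On the higher Cheeger inequality in Euclidean domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^N$ be a bounded open set. We prove that the $k$-th variational eigenvalue of the Dirichlet $p$-Laplacian and the energy of a spectral minimal $k$-partition satisfy
\[
\lambda_k(p;\Omega)\le \LL_k(p;\Omega)\le C^p\lambda_k(p;\Omega)
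\]
with a constant $C$ independent of $\Omega$, $k$, $p$ and $N$. Consequently, for Lipschitz $\Omega$, the $k$-th Cheeger constant $h_k(\Omega)$ determines $\lim_{p\to1}\lambda_k(p;\Omega)$ up to an absolute factor. For the Laplacian we find the optimal constants as $N\to+\infty$: uniformly in $\Omega$ and $k$,
\[
\LL_k(2;\Omega)\le\Big(\frac{e^2}{4}+o(1)\Big)\lambda_k(2;\Omega)
\quad\text{and}\quad
h_k(\Omega)\le (e+o(1))\sqrt{\lambda_k(2;\Omega)}.
\]
In particular, the logarithmic loss in $k$ which is necessary on graphs and manifolds does not occur for Euclidean domains.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout the paper, $\Omega$ is a nonempty bounded open subset of $\R^N$, $N\ge2$, and $p\in(1,+\infty)$. Functions in $W^{1,p}_0(\Omega)$ are extended by zero. To a measurable set $E\subset\Omega$ we associate its Cheeger constant and its first eigenvalue,
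\[
h_1(E):=\inf_{F\subset E,\ |F|>0}\frac{P(F)}{|F|},\qquad
\lambda_1(p;E):=\inf\left\{\frac{\|\nabla u\|_p^p}{\|u\|_p^p}:~0\not\equiv u\in W^{1,p}_0(\Omega),~u=0\text{ a.e.\ outside }E\right\},
\]
where $P$ is the perimeter in $\R^N$ and $\inf\emptyset=+\infty$. Following Bobkov and Parini \cite{BP}, we define the \emph{$k$-th Cheeger constant} and the energy of a \emph{spectral minimal $k$-partition} by
\[
h_k(\Omega):=\inf\max_{i=1,\dots,k}h_1(E_i),\qquad
\LL_k(p;\Omega):=\inf\max_{i=1,\dots,k}\lambda_1(p;E_i).
\]
Both infima run over pairwise disjoint sets $E_1,\dots,E_k\subset\Omega$ of positive measure.

These quantities are the geometric counterparts of the variational eigenvalues of the Dirichlet $p$-Laplacian \cite{GP},
\[
\lambda_k(p;\Omega):=\inf_{A\in\mathcal A_k}\max_{u\in A}\|\nabla u\|_p^p .
\]
Here $\mathcal A_k$ consists of the compact symmetric sets $A\subset\{u\in W^{1,p}_0(\Omega):\|u\|_p=1\}$ of Krasnoselskii genus at least $k$, which means that every odd continuous map $A\to\R^{k-1}$ has a zero. For $p=2$ one recovers the usual Dirichlet eigenvalues. Testing with disjointly supported functions, and applying Cheeger's inequality in each $E_i$ (see \cite[Section~5]{BP}), one gets
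\begin{equation}\label{eq:easy}
\lambda_k(p;\Omega)\le\LL_k(p;\Omega)
\qquad\text{and}\qquad
h_k(\Omega)\le p\,\LL_k(p;\Omega)^{1/p}.
\end{equation}

Assume for a moment that $\Omega$ is Lipschitz. Then $\Lambda_k(\Omega):=\lim_{p\to1}\lambda_k(p;\Omega)$ exists and is the $k$-th variational eigenvalue of the $1$-Laplacian \cite{LS}. It equals $h_k(\Omega)$ for $k=1$ \cite{KF} and for $k=2$ \cite{Parini}, whereas for $k\ge3$ the result of \cite{Parini} is the one-sided bound
\begin{equation}\label{eq:onesided}
\Lambda_k(\Omega)\le h_k(\Omega).
\end{equation}
The obstruction is that a $k$-th eigenfunction may have few nodal domains. Bobkov and Parini bypassed it by proving that $\LL_k(p;\Omega)\to h_k(\Omega)$ as $p\to1$. This leaves open how well the partition problems describe the spectrum itself, that is, to what extent \eqref{eq:onesided} and the first inequality in \eqref{eq:easy} can be reversed.

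Such reverse estimates are known as \emph{higher Cheeger inequalities}. For graphs, Lee, Oveis Gharan and Trevisan \cite{LOT} proved that $h_k\le Ck^2\sqrt{\lambda_k}$, and Miclo \cite{Miclo} obtained a bound with polynomial dependence on $k$ for compact manifolds. Recently Li \cite{Li} proved the sharp graph inequality $h_k\le C\sqrt{\lambda_k\log(k+1)}$. A logarithmic loss is necessary already on round spheres, see Remark~\ref{rem:sphere}. For the Laplacian in Euclidean domains, eigenvalues can be counted by disjoint cubes through classical covering arguments, cf.\ \cite{Roz,Fef}, but the resulting constants depend on $N$. In the plane, Weyl's law and the honeycomb theorem of Zhang \cite{Zhang} show that $\LL_k(2;\Omega)/\lambda_k(2;\Omega)\to1.479\ldots$ as $k\to+\infty$ for each fixed $\Omega$.

Our first main result, Theorem~\ref{thm:A}, shows that in Euclidean domains neither $k$ nor $N$ has to enter the constant, and that this holds for every $p$. Namely,
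\[
\LL_k(p;\Omega)\le C^p\lambda_k(p;\Omega),
\qquad\text{and hence}\qquad
\lambda_k(p;\Omega)\ge\left(\frac{h_k(\Omega)}{Cp}\right)^p,
\]
with an absolute constant $C$. In particular, \eqref{eq:onesided} can be reversed up to the factor $C$.

Our second main result, Theorem~\ref{thm:B}, identifies the best constants for the Laplacian in high dimension:
\[
\lim_{N\to+\infty}\ \sup_{\Omega\subset\R^N,\ k\ge1}\frac{\LL_k(2;\Omega)}{\lambda_k(2;\Omega)}=\frac{e^2}{4},
\qquad
\lim_{N\to+\infty}\ \sup_{\Omega\subset\R^N,\ k\ge1}\frac{h_k(\Omega)}{\sqrt{\lambda_k(2;\Omega)}}=e.
\]
Thus, to pass from Cheeger's inequality $h_1\le2\sqrt{\lambda_1}$ to all the eigenvalues at once, the constant $2$ has to be replaced, asymptotically, by $e$. We do not determine the best constants in a fixed dimension, nor for $p\ne2$.

\medskip
Section~\ref{sec:general} contains the proof of Theorem~\ref{thm:A}. Section~\ref{sec:sharp}, which is independent of it, is concerned with the sharp constants. In Section~\ref{sec:applications} we derive consequences for the $1$-Laplacian and for ratios of eigenvalues, and we show that $h_k(\Omega)\le13\sqrt{\lambda_k(2;\Omega)}$ in every dimension.

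\section{Comparison of eigenvalues and spectral minimal partitions}\label{sec:general}

We prove a more general statement, in which the number of sets may exceed the index of the eigenvalue. No attempt is made to optimize the constant.

\begin{thm}\label{thm:A}
Let $C=4\cdot10^5$. For every bounded open set $\Omega\subset\R^N$, every $p>1$, and all $m\ge k\ge1$,
\[
\LL_m(p;\Omega)\le C^p\Big(\frac mk\Big)^{p/N}\lambda_k(p;\Omega).
\]
\end{thm}

The proof has two steps. If $\LL_m(p;\Omega)$ is large, then all functions of low energy concentrate on a common weight of small integral (Lemma~\ref{lem:weight}). On the other hand, a set of genus $k$ cannot concentrate on such a weight (Lemma~\ref{lem:width}). The first step combines Lieb's averaging over translations \cite{Lieb83} with random ball partitions in the spirit of \cite{CCGGP,LOT}. We write $B_R$ for the open ball of radius $R$ centered at the origin.

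\begin{lem}\label{lem:weight}
Let $L,R>0$, and assume that $L^p<\LL_m(p;\Omega)$. Then there is a measurable function $\omega:\R^N\to[0,1]$ such that $\int\omega\,dx\le e\,m|B_R|$ and
\[
L\,\|(1-\omega)^{1/p}u\|_p\le\|\nabla u\|_p+\frac{15(1+N/p)}{R}\,\|u\|_p
\qquad\text{for all }u\in W^{1,p}_0(\Omega).
\]
\end{lem}

\begin{proof}
Let $\phi(x):=(R-|x|)_+$, and let $Z$ be a Poisson point process of intensity $1/|B_R|$ in the bounded set $\Omega+B_R$. For $z\in Z$ put
\[
\eta_z(x):=\Big(\phi(x-z)-\max_{z'\in Z\setminus\{z\}}\phi(x-z')\Big)_+ ,
\]
an empty maximum being zero. These functions are $2$-Lipschitz and the sets $\{\eta_z>0\}$ are pairwise disjoint. Hence $\sum_z|\nabla\eta_z|^p\le2^p$ almost everywhere.

The number $a:=\E\sum_z\eta_z(x)^p$ is the same for all $x\in\Omega$. With probability $1/e$ the ball $x+B_R$ contains exactly one point of $Z$, which is then uniformly distributed. Therefore
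\begin{equation}\label{eq:a}
a\ge\frac1{e|B_R|}\int\phi^p\,dx=\frac{R^p}{e}\prod_{j=1}^N\Big(1+\frac pj\Big)^{-1}.
\end{equation}
Since
\[
\sum_{j=1}^N\log\Big(1+\frac pj\Big)\le\int_0^N\log\Big(1+\frac pt\Big)dt\le p+p\log\Big(1+\frac Np\Big),
\]
we obtain
\begin{equation}\label{eq:kappa}
2a^{-1/p}\le \frac{2e^2(1+N/p)}{R}\le\frac{15(1+N/p)}{R}.
\end{equation}

Call $z\in Z$ \emph{good} if $\|\nabla(\eta_zu)\|_p<L\|\eta_zu\|_p$ for some $u\in W^{1,p}_0(\Omega)$, and \emph{bad} otherwise. This condition is measurable, as it can be tested on a countable dense set of functions. A good point satisfies $\lambda_1(p;\Omega\cap\{\eta_z>0\})<L^p$, so there are fewer than $m$ good points. Define
\[
\omega:=\frac1a\,\E\sum_{z\text{ good}}\eta_z^p\quad\text{in }\Omega,\qquad \omega:=0\quad\text{outside }\Omega.
\]
Then $0\le\omega\le1$, and \eqref{eq:a} gives $\int\omega\,dx\le ma^{-1}\int\phi^p\,dx\le e\,m|B_R|$. Finally, by Minkowski's inequality,
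\begin{align*}
La^{1/p}\|(1-\omega)^{1/p}u\|_p
&=\Big(\E\sum_{z\text{ bad}}L^p\|\eta_zu\|_p^p\Big)^{1/p}\\
&\le\Big(\E\sum_{z\in Z}\|\eta_z\nabla u+u\nabla\eta_z\|_p^p\Big)^{1/p}
\le a^{1/p}\|\nabla u\|_p+2\|u\|_p,
\end{align*}
and we conclude by \eqref{eq:kappa}.
\end{proof}

In the second step, for $p\le N$, we pass to $L^2$ by the Mazur map and use Gaussian smoothing, as in Ledoux's proof of Buser's inequality \cite{Ledoux}. For $p>N$ a covering argument is enough, because its exponential constants appear under a $p$-th root.

\begin{lem}\label{lem:width}
Let $A\in\mathcal A_k$ and $M:=\max_{u\in A}\|\nabla u\|_p$. Let $\omega:\R^N\to[0,1]$ be integrable, and assume that $\|(1-\omega)^{1/p}u\|_p\le\frac1{20}$ for all $u\in A$. Then
\[
\int\omega\,dx\ge k|B_\varrho|,\qquad\text{where }\ \varrho:=\frac{1+N/p}{600M}.
\]
\end{lem}

\begin{proof}
(a) \underline{$p\le N$}. For $u\in A$ put $v:=|u|^{p/2}\sgn u$ and $f:=|u|^p\sgn u$. The map $u\mapsto v$ is odd and continuous from $A$ to the unit sphere of $L^2(\R^N)$. Moreover, $f\in W^{1,1}(\R^N)$, $\|\nabla f\|_1\le pM$ by H\"older's inequality, and $|v(x)-v(y)|^2\le2|f(x)-f(y)|$. Let $G$ be a standard Gaussian vector in $\R^N$, and let $K:=48pM$. With the unitary Fourier transform,
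\[
2\int\big(1-e^{-|\xi|^2/(2K^2)}\big)|\hat v|^2\,d\xi
=\E\|v(\cdot+G/K)-v\|_2^2
\le\frac2K\int\E|G\cdot\nabla f|\,dx\le\frac{2pM}K .
\]
Let $\Pi$ be the orthogonal projection onto the frequencies $|\xi|\le K$. Since $1-e^{-1/2}>\frac13$, we get $\|v-\Pi v\|_2\le\frac14$. By assumption, $\|\sqrt\omega\,v\|_2^2\ge1-20^{-p}\ge\frac9{16}$. Hence the operator $T:=\sqrt\omega\,\Pi$ satisfies $\|Tv\|_2\ge\frac12$ for every $u\in A$.

The operator $T$ is Hilbert--Schmidt, and the trace of $T^*T$ equals $(2\pi)^{-N}|B_K|\int\omega\,dx$. As $A\in\mathcal A_k$, for some $u\in A$ the function $v$ is orthogonal to the eigenfunctions associated with the $k-1$ largest eigenvalues of $T^*T$. Thus the $k$-th eigenvalue is at least $\frac14$, and
\[
\frac k4\le(2\pi)^{-N}|B_K|\int\omega\,dx.
\]
Stirling's formula gives $|B_1|^2\le(2\pi e/N)^N$, while $p\le N$ gives $K\varrho\le96N/600\le N/(2e)$. Consequently $(2\pi)^{-N}|B_K||B_\varrho|\le2^{-N}\le\frac14$, and the claim follows.

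(b) \underline{$p>N$}. Let $r:=1/(60M)$. The balls of radius $r$ centered at the points of a maximal $r$-separated subset of $\R^N$ cover $\R^N$ with multiplicity at most $3^N$. Let $B$ be one of them, and let $u_B$ be the mean of $u$ over $B$. Integration along segments yields $\int_B|u-u_B|^p\,dx\le2^N(2r)^p\int_B|\nabla u|^p\,dx$, so that
\[
\|u-u_B\|_{L^p(B)}\le4r\|\nabla u\|_{L^p(B)}.
\]
Call $B$ \emph{heavy} if $\int_B\omega\,dx\ge|B|/2$. If $B$ is not heavy, then
\[
\|u_B\|_{L^p(B)}\le2\|(1-\omega)^{1/p}u_B\|_{L^p(B)}\le2\|(1-\omega)^{1/p}u\|_{L^p(B)}+2\|u-u_B\|_{L^p(B)} .
\]
Suppose that fewer than $k$ balls are heavy. Then some $u\in A$ has zero mean on each heavy ball. For this $u$ and for every ball of the covering,
\[
\|u\|_{L^p(B)}\le12r\|\nabla u\|_{L^p(B)}+2\|(1-\omega)^{1/p}u\|_{L^p(B)}.
\]
Taking the $\ell^p$ norm over the balls, we arrive at $1\le3^{N/p}\big(\frac15+\frac1{10}\big)<1$, which is absurd. Hence at least $k$ balls are heavy, and
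\[
\int\omega\,dx\ge\frac{k|B_r|}{2\cdot3^N}\ge k|B_{r/5}|\ge k|B_\varrho|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix $A\in\mathcal A_k$, let $M$ and $\varrho$ be as in Lemma~\ref{lem:width}, and put
\[
\tau:=(m/k)^{1/N}\ge1,\qquad R:=\frac{\varrho}{2\tau},\qquad L:=C\tau M .
\]
Suppose that $L^p<\LL_m(p;\Omega)$, and let $\omega$ be given by Lemma~\ref{lem:weight}. For $u\in A$ we have
\[
\|(1-\omega)^{1/p}u\|_p\le\frac{M+18000\,\tau M}{L}\le\frac1{20},
\]
whereas $\int\omega\,dx\le e\,2^{-N}k|B_\varrho|<k|B_\varrho|$. This contradicts Lemma~\ref{lem:width}. Hence $\LL_m(p;\Omega)\le(C\tau M)^p$, and it remains to take the infimum over $A$.
\end{proof}

\section{Sharp constants for the Laplacian}\label{sec:sharp}

In this section $p=2$, and we omit it from the notation.

\begin{thm}\label{thm:B}
For every $\delta>0$ there exists $N_0$ such that, for all $N\ge N_0$, all bounded open sets $\Omega\subset\R^N$ and all $k\ge1$,
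\[
\LL_k(\Omega)\le\Big(\frac{e^2}4+\delta\Big)\lambda_k(\Omega)
\qquad\text{and}\qquad
h_k(\Omega)\le(e+\delta)\sqrt{\lambda_k(\Omega)}.
\]
Neither $e^2/4$ nor $e$ can be replaced by a smaller number.
\end{thm}

We need some notation. For a measurable set $D\subset\Omega$, let $H(D)$ be the closed subspace of $W^{1,2}_0(\Omega)$ formed by the functions vanishing a.e.\ outside $D$. We always choose representatives which vanish everywhere outside $D$. The space $H(D)$ is stable under composition with Lipschitz functions vanishing at zero, and it is compactly embedded in $L^2(\Omega)$. Unless $H(D)=\{0\}$, the Dirichlet integral on $H(D)$ has eigenvalues $\lambda_1(D)=\mu_1\le\mu_2\le\cdots$ and $L^2$-orthonormal eigenfunctions $\psi_j$. These are bounded, by the usual argument based on the test functions $(\pm\psi_j-t)_+$. For $\lambda>0$ we set
\[
n_\lambda(D):=\Big\|\sum_{\mu_j\le\lambda}\psi_j^2\Big\|_\infty,
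\qquad
S_\lambda(D):=\sum_j(\lambda-\mu_j)_+,
\]
empty sums being zero.

It is convenient to express volumes in units of energy by means of the decreasing function
\[
\F(v):=\frac{\pi eN}{2}\,v^{-2/N},\qquad v>0.
\]
If $u\in H(E)$ and $\|u\|_2=1$, then Jensen's inequality and the Euclidean logarithmic Sobolev inequality \cite{Weissler} give
\[
-\log|E|\le\int u^2\log u^2\,dx\le\frac N2\log\Big(\frac{2}{\pi eN}\|\nabla u\|_2^2\Big).
\]
In other words,
\begin{equation}\label{eq:FK}
\F(|E|)\le\lambda_1(E).
\end{equation}

The partition will be built one set at a time, according to the following scheme.
\begin{enumerate}[label={\rm(\Roman*)}]
\item In high dimension, passing to a suitable subset increases $\lambda_1(E)$ and $\F(|E|)$ by essentially the same amount.
\item As a consequence, every $D$ with $\lambda_1(D)\le\lambda$ contains a set whose first eigenvalue is at most about $\frac{e^2}4\lambda$ and whose measure is much smaller than $1/n_\lambda(D)$.
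\item The removal of such a set hardly changes $S_\lambda(D)$, so it can be repeated $k$ times.
\end{enumerate}

\subsection{Passing to a subset}
The following lemma is a spectral form of the entropy power inequality. Its proof combines the averaging of \cite{Lieb83} with Lieb's derivation of that inequality \cite{Lieb78} from the sharp Young inequality \cite{Beckner,BL}. The latter states that, for $x_1,x_2>0$ with $x_1+x_2<1$,
\begin{equation}\label{eq:young}
\|f_1*f_2\|_{\frac1{1-x_1-x_2}}\le e^{\frac N2(\gamma(x_1)+\gamma(x_2)-\gamma(x_1+x_2))}\,\|f_1\|_{\frac1{1-x_1}}\|f_2\|_{\frac1{1-x_2}},
\end{equation}
where $\gamma(x):=x\log x-(1-x)\log(1-x)$.

\begin{lem}\label{lem:cut}
For every $\eps\in(0,1)$ there exists $N_0$ such that the following holds for $N\ge N_0$. If $\lambda_1(E)<+\infty$ and $s>0$, then there is a set $E'\subset E$ with
\[
\lambda_1(E')\le(1+\eps)\big(\lambda_1(E)+s\big)
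\qquad\text{and}\qquad
\F(|E'|)\ge(1-\eps)\big(\F(|E|)+s\big).
\]
\end{lem}

\begin{proof}
Let $u\ge0$ be a first eigenfunction of $E$ with $\|u\|_2=1$. Let $g$ be the centered Gaussian density with covariance $\sigma^2I$, where $\sigma^2:=N/(4s)$. Let $Y$ be a random point with density $u^2*g$, and define
\[
u_y(x):=u(x)\sqrt{\frac{g(x-y)}{(u^2*g)(y)}},\qquad y\in\R^N .
\]
Then $u_y\in H(E)$ and $\|u_y\|_2=1$. Since $\int\nabla g\,dx=0$ and $\int|\nabla\sqrt g|^2\,dx=s$, Fubini's theorem gives
\begin{equation}\label{eq:cutenergy}
\E\|\nabla u_Y\|_2^2=\lambda_1(E)+s.
\end{equation}

Assume $N\ge4$, and put $\alpha:=N^{-1/2}$ and $\theta:=s/(\F(|E|)+s)$. By H\"older's inequality,
\[
J:=\E\int u_Y^{2-2\alpha}\,dx=\int(u^2*g)^\alpha\,\big(u^{2-2\alpha}*g^{1-\alpha}\big)\,dy
\le\|u^{2-2\alpha}*g^{1-\alpha}\|_{\frac1{1-\alpha}} .
\]
We apply \eqref{eq:young} with $x_1=\theta\alpha$ and $x_2=(1-\theta)\alpha$. The three factors on the right-hand side are estimated by Taylor's formula, by H\"older's inequality on $E$, and by direct computation:
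\begin{align*}
\gamma(x_1)+\gamma(x_2)-\gamma(\alpha)&=\alpha\log\big(\theta^\theta(1-\theta)^{1-\theta}\big)+O(\alpha^2),\\
\|u^{2-2\alpha}\|_{\frac1{1-x_1}}&\le|E|^{(1-\theta)\alpha},\\
\|g^{1-\alpha}\|_{\frac1{1-x_2}}&=(2\pi\sigma^2)^{\frac{N\theta\alpha}2}\Big(\frac{1-x_2}{1-\alpha}\Big)^{\frac{N(1-x_2)}2}
=(2\pi e\sigma^2)^{\frac{N\theta\alpha}2}e^{O(N\alpha^2)} .
\end{align*}
The implied constants are absolute. Now $|E|^{2/N}=\pi eN/(2\F(|E|))$ and $2\pi e\sigma^2=\pi eN/(2s)$. By the choice of $\theta$, there is an absolute constant $c$ such that
\begin{equation}\label{eq:J}
J^{\frac{2}{N\alpha}}\le\frac{\pi eN}{2}\,\frac{e^{c\alpha}}{\F(|E|)+s},
\qquad\text{that is,}\qquad
\F(J^{1/\alpha})\ge e^{-c\alpha}\big(\F(|E|)+s\big).
\end{equation}

Define $t>0$ by $t^{2\alpha}J=\alpha^2$. As $\min\{u_y,t\}^2\le t^{2\alpha}u_y^{2-2\alpha}$, we have $\E\|\min\{u_Y,t\}\|_2^2\le\alpha^2$, and the triangle inequality yields $\E\|(u_Y-t)_+\|_2^2\ge(1-\alpha)^2$. Comparing with \eqref{eq:cutenergy}, we find $y$ such that $(u_y-t)_+$ is nontrivial and has Rayleigh quotient at most $(1-\alpha)^{-2}(\lambda_1(E)+s)$. The set $E':=\{u_y>t\}$ has measure at most $t^{-2}=\alpha^{-2/\alpha}J^{1/\alpha}$. In view of \eqref{eq:J},
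\[
\lambda_1(E')\le\frac{\lambda_1(E)+s}{(1-\alpha)^2},
\qquad
\F(|E'|)\ge\alpha^{4\alpha}e^{-c\alpha}\big(\F(|E|)+s\big).
\]
Since $\alpha\to0$ as $N\to+\infty$, the lemma follows.
\end{proof}

\subsection{A set of small measure}
Fix a measurable set $D\subset\Omega$ and a real number $\lambda\ge\lambda_1(D)$, and write $n:=n_\lambda(D)\in(0,+\infty)$. For $L\ge\lambda$ define
\[
\Psi(L):=\sup\{\F(|E|):~E\subset D,~\lambda_1(E)\le L\}.
\]
This function is nondecreasing, and $0<\Psi(L)\le L$ by \eqref{eq:FK}.

We first bound $n$ in terms of $\Psi$. The argument is a Moser iteration with small steps. It is modelled on the derivation of sharp heat kernel bounds from logarithmic Sobolev inequalities \cite{DS,BCL}, with the heat flow replaced by extremal functions in a spectral subspace.

\begin{lem}\label{lem:moser}
For every $\eps\in(0,1)$ there is a constant $C_\eps$, depending only on $\eps$, such that
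\[
\log\F(1/n)\le\int_0^1\log\Psi\left(\frac{(1+\eps)^3\lambda}{1-w^2}\right)dw+\frac{C_\eps}N .
\]
\end{lem}

\begin{proof}
Let $X$ be the span of the eigenfunctions $\psi_j$ of $D$ with $\mu_j\le\lambda$, and put
\[
M_q:=\max\{\|f\|_q:~f\in X,~\|f\|_2=1\},\qquad 2\le q\le+\infty .
\]
Then $M_2=1$ and $\liminf_{q\to+\infty}M_q\ge M_\infty=\sqrt n$.

Let $r\ge2$ and $q:=(1+\eps)r$, and let $f$ be a maximizer for $M_q$. The Lagrange multiplier rule reads
\[
\int|f|^{q-2}f\,\zeta\,dx=M_q^q\int f\zeta\,dx\qquad\text{for all }\zeta\in X.
\]
Choose $\zeta:=\sum_j\mu_j\langle f,\psi_j\rangle\psi_j\in X$, which satisfies $\int\zeta\varphi\,dx=\int\nabla f\cdot\nabla\varphi\,dx$ for all $\varphi\in H(D)$. Since $f$ is bounded, $|f|^{q-2}f\in H(D)$, and we get
\[
(q-1)\int|f|^{q-2}|\nabla f|^2\,dx=M_q^q\,\|\nabla f\|_2^2\le\lambda M_q^q .
\]
Put $\beta:=\eps/(1+\eps)=1-r/q$. The function $u:=(|f|/M_q)^{q/2}\in H(D)$ then satisfies
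\[
\|u\|_2=1,\qquad\|\nabla u\|_2^2\le\frac{q^2\lambda}{4(q-1)},\qquad\int u^{2-2\beta}\,dx\le\Big(\frac{M_r}{M_q}\Big)^r .
\]
Define $t>0$ by $t^{2\beta}(M_r/M_q)^r=\beta^2$. Then $\|\min\{u,t\}\|_2\le\beta$, so that $\|(u-t)_+\|_2\ge1-\beta=(1+\eps)^{-1}$. Hence the set $E:=\{u>t\}\subset D$ satisfies
\begin{equation}\label{eq:mos1}
\lambda_1(E)\le(1+\eps)^2\frac{q^2\lambda}{4(q-1)} .
\end{equation}
Moreover, $t^2\le1/|E|$ and $\beta/r=1/r-1/q$. The definition of $t$ thus gives
\begin{equation}\label{eq:mos2}
\log\frac{M_q}{M_r}\le\Big(\frac1r-\frac1q\Big)\Big(\log\frac1{|E|}+c_\eps\Big),
\qquad c_\eps:=\frac2\beta\log\frac1\beta .
\end{equation}

Now let $q_i:=2(1+\eps)^i$ and $w_i:=1-2/q_i$, so that $w_0=0$ and $w_i\uparrow1$. For $i\ge1$, let $E_i$ be the set just constructed for $(r,q)=(q_{i-1},q_i)$. If $w\in[w_{i-1},w_i]$, then
\[
1-w^2\le(1-w_{i-1})(1+w_i)=(1+\eps)\,\frac{4(q_i-1)}{q_i^2}.
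\]
By \eqref{eq:mos1}, it follows that
\begin{equation}\label{eq:mos3}
\F(|E_i|)\le\Psi\left(\frac{(1+\eps)^3\lambda}{1-w^2}\right)\qquad\text{for }w\in[w_{i-1},w_i].
\end{equation}
Summing \eqref{eq:mos2} over $i$, we obtain
\[
\log n\le c_\eps+\sum_{i\ge1}(w_i-w_{i-1})\log\frac1{|E_i|}.
\]
The series converges because of $|E_i|\le|\Omega|$, \eqref{eq:mos3} and $\Psi(L)\le L$. Multiply this inequality by $2/N$ and add $\log(\pi eN/2)$ to both sides. As the weights $w_i-w_{i-1}$ add up to one, \eqref{eq:mos3} yields the claim with $C_\eps=2c_\eps$.
\end{proof}

Inserting the bound $\Psi(L)\le L$ in Lemma~\ref{lem:moser} produces the constant $e^2/4$, since
\begin{equation}\label{eq:e24}
\int_0^1\log\frac1{1-w^2}\,dw=\log\frac{e^2}4 .
\end{equation}
The main point of the next proof is that a deficit in $\Psi(L)\le L$ at the level $L\approx\frac{e^2}4\lambda$ propagates to all lower levels by Lemma~\ref{lem:cut}. It then lowers the bound for $\F(1/n)$ by at least the same amount.

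\begin{prop}\label{prop:cell}
For every $\eps\in(0,\frac13)$ there exists $N_0$, depending only on $\eps$, such that for $N\ge N_0$ there is a set $E\subset D$ with
\[
\lambda_1(E)\le(1+\eps)^{15}\,\frac{e^2}4\,\lambda
\qquad\text{and}\qquad
n_\lambda(D)\,|E|\le(1+\eps)^{-N/2}.
\]
\end{prop}

\begin{proof}
Put
\[
L:=\frac{e^2}4(1+\eps)^3\lambda,\qquad
b(w):=\frac{e^2}4(1-w^2),\qquad
x:=\min\left\{1,\frac{\Psi((1+\eps)L)}{(1-\eps)L}\right\}\in(0,1].
\]
We claim that, for large $N$,
\begin{equation}\label{eq:deficit}
\Psi(L')\le L'-(1-x)L\qquad\text{whenever }\lambda\le L'<L .
\end{equation}
If $x=1$, this follows from \eqref{eq:FK}. If $x<1$, take any $E\subset D$ with $\lambda_1(E)\le L'$ and apply Lemma~\ref{lem:cut} with $s=L-L'$. It gives
\[
(1-\eps)\big(\F(|E|)+L-L'\big)\le\Psi((1+\eps)L)=(1-\eps)xL,
\]
which proves \eqref{eq:deficit}.

The argument of $\Psi$ in Lemma~\ref{lem:moser} equals $L/b(w)$. Let $w_*:=\sqrt{1-4/e^2}$, so that $b(w)>1$ for $0\le w<w_*$. For these $w$, \eqref{eq:deficit} and Bernoulli's inequality imply
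\[
\Psi\Big(\frac L{b(w)}\Big)\le\frac L{b(w)}\big(1-b(w)(1-x)\big)\le\frac L{b(w)}\,x^{b(w)} .
\]
For $w\ge w_*$ we simply use $\Psi(L/b(w))\le L/b(w)$. By \eqref{eq:e24}, $\int_0^1\log b\,dw=0$. Furthermore, $e^2>7.2$ gives $w_*>\frac23$, and hence
\[
\int_0^{w_*}b(w)\,dw=w_*\,\frac{e^2+2}6>1 .
\]
As $\log x\le0$, Lemma~\ref{lem:moser} now yields
\[
\F(1/n)\le e^{C_\eps/N}xL.
\]

For $N$ large in terms of $\eps$, we deduce that $\F(1/n)\le2L$ and $\Psi((1+\eps)L)>(1-2\eps)\F(1/n)$. Thus there is a set $E_0\subset D$ with
\[
\lambda_1(E_0)\le(1+\eps)L\qquad\text{and}\qquad \F(|E_0|)\ge(1-2\eps)\F(1/n).
\]
Applying Lemma~\ref{lem:cut} to $E_0$ with $s=5\eps\F(1/n)\le10\eps L$, we obtain $E\subset E_0$ such that
\[
\lambda_1(E)\le(1+\eps)(1+11\eps)L\le(1+\eps)^{12}L
\]
and
\[
\F(|E|)\ge(1-\eps)(1+3\eps)\F(1/n)\ge(1+\eps)\F(1/n).
\]
These are the two required inequalities.
\end{proof}

\subsection{Construction of the partition}

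\begin{lem}\label{lem:remove}
Let $E\subset D\subset\Omega$ be measurable sets with $\lambda_1(E)<+\infty$, and let $\lambda>0$ and $\eps\in(0,1)$. Then there is a set $E'\subset E$ such that $\lambda_1(E')\le(1-\eps)^{-2}\lambda_1(E)$ and
\[
S_\lambda(D\setminus E')\ge S_\lambda(D)-n_\lambda(D)\,|E|\,\big(\lambda+\eps^{-2}\lambda_1(E)\big).
\]
\end{lem}

\begin{proof}
Let $u\ge0$ be a first eigenfunction of $E$ with $\|u\|_2=1$. Put $t:=\eps|E|^{-1/2}$ and $E':=\{u>t\}$. Since $\|(u-t)_+\|_2\ge1-\eps$, the first assertion holds.

The function $\chi:=(1-u/t)_+$ takes values in $[0,1]$, vanishes on $E'$, equals one outside $E$, and satisfies $\|\nabla\chi\|_2^2\le\eps^{-2}|E|\lambda_1(E)$. For the eigenfunctions $\psi_j$ of $D$ with $\mu_j\le\lambda$, put $f_j:=\chi\psi_j$. As $\chi$ and $\psi_j$ are bounded, we have $f_j\in H(D\setminus E')$ and $\chi^2\psi_j\in H(D)$. By Bessel's inequality, $\sum_j\langle f_j,\varphi\rangle^2\le\|\varphi\|_2^2$ for every $\varphi\in L^2(\Omega)$. Expanding the functions $f_j$ with respect to the eigenpairs $(\mu_i',\psi_i')$ of $D\setminus E'$, we find
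\[
\sum_j\big(\lambda\|f_j\|_2^2-\|\nabla f_j\|_2^2\big)=\sum_i(\lambda-\mu_i')\sum_j\langle f_j,\psi_i'\rangle^2\le S_\lambda(D\setminus E').
\]
On the other hand, testing the equation for $\psi_j$ with $\chi^2\psi_j$ shows that the left-hand side equals
\[
\sum_j(\lambda-\mu_j)\int\chi^2\psi_j^2\,dx-\int|\nabla\chi|^2\sum_j\psi_j^2\,dx
\ \ge\ S_\lambda(D)-n_\lambda(D)\big(\lambda|E|+\|\nabla\chi\|_2^2\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix $\eps\in(0,\frac13)$ and put $\Theta:=(1+\eps)^{15}e^2/4$. Let $N$ be so large that Proposition~\ref{prop:cell} applies and
\begin{equation}\label{eq:large}
(1+\eps)^{1-N/2}\big(1+\eps^{-2}\Theta\big)\le\eps .
\end{equation}
These conditions involve only $\eps$. Let $\lambda:=(1+\eps)\lambda_k(\Omega)$ and $D_0:=\Omega$, so that $S_\lambda(D_0)\ge k\eps\lambda_k(\Omega)$.

Suppose that $0\le i<k$ and that a set $D_i$ with $S_\lambda(D_i)\ge(k-i)\eps\lambda_k(\Omega)$ has been constructed. Since $S_\lambda(D_i)>0$, we have $\lambda_1(D_i)<\lambda$. Apply Proposition~\ref{prop:cell} to $D_i$, and then Lemma~\ref{lem:remove} to the resulting set. In view of \eqref{eq:large}, we obtain $E_{i+1}\subset D_i$ such that
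\[
\lambda_1(E_{i+1})\le\frac{\Theta\lambda}{(1-\eps)^2}
\qquad\text{and}\qquad
S_\lambda(D_i\setminus E_{i+1})\ge S_\lambda(D_i)-\eps\lambda_k(\Omega).
\]
We can therefore continue with $D_{i+1}:=D_i\setminus E_{i+1}$. After $k$ steps we have pairwise disjoint sets $E_1,\dots,E_k$, and hence
\[
\LL_k(\Omega)\le\frac{(1+\eps)^{16}}{(1-\eps)^2}\,\frac{e^2}4\,\lambda_k(\Omega).
\]
Together with \eqref{eq:easy}, this proves both inequalities of the theorem if $\eps$ is small enough.

It remains to prove optimality. Among $k$ disjoint subsets of $\Omega$, one has measure at most $|\Omega|/k$. By the isoperimetric inequality, $h_k(\Omega)\ge N(k|B_1|/|\Omega|)^{1/N}$. Weyl's law states that $\sqrt{\lambda_k(\Omega)}\sim2\pi\big(k/(|B_1||\Omega|)\big)^{1/N}$ as $k\to+\infty$. Consequently,
\begin{equation}\label{eq:weyl}
\liminf_{k\to+\infty}\frac{h_k(\Omega)}{\sqrt{\lambda_k(\Omega)}}\ge\frac{N|B_1|^{2/N}}{2\pi},
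\end{equation}
and the right-hand side tends to $e$ as $N\to+\infty$ by Stirling's formula. Thus $e$ is optimal, and so is $e^2/4$, because $\LL_k(\Omega)\ge h_k(\Omega)^2/4$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The $1$-Laplacian and ratios of eigenvalues}

\begin{cor}\label{cor:main}
Let $C$ be the constant of Theorem~\ref{thm:A}, and let $m\ge k\ge1$.
\begin{enumerate}[label={\rm(\roman*)}]
\item For every bounded open set $\Omega$ and every $p>1$,
\[
\lambda_k(p;\Omega)\ge\left(\frac{h_k(\Omega)}{Cp}\right)^p
\qquad\text{and}\qquad
\lambda_m(p;\Omega)\le C^p\Big(\frac mk\Big)^{p/N}\lambda_k(p;\Omega).
\]
\item If $\Omega$ is also Lipschitz, then
\[
\frac{h_k(\Omega)}C\le\Lambda_k(\Omega)\le h_k(\Omega)
\qquad\text{and}\qquad
h_m(\Omega)\le C\Big(\frac mk\Big)^{1/N}h_k(\Omega).
\]
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{eq:easy} and Theorem~\ref{thm:A}, both $\lambda_m(p;\Omega)$ and $(h_m(\Omega)/p)^p$ are at most $C^p(m/k)^{p/N}\lambda_k(p;\Omega)$. This gives (i). For (ii), let $p\to1$ and use \eqref{eq:onesided}.
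\end{proof}

The bounds on ratios are nonlinear counterparts of the universal inequalities for the Dirichlet Laplacian in \cite{CY,HH}.

\begin{rem}
The constant in the first inequality of (ii) cannot be smaller than $e/2$. Indeed, let $1<p<2$, and let $\psi$ range over the $L^2$ unit sphere in the span of the first $k$ eigenfunctions of the Laplacian. The functions $|\psi|^{2/p}\sgn\psi$ form an element of $\mathcal A_k$, and H\"older's inequality gives $\lambda_k(p;\Omega)^{1/p}\le\frac2p\sqrt{\lambda_k(2;\Omega)}$. Hence $\Lambda_k(\Omega)\le2\sqrt{\lambda_k(2;\Omega)}$, and the claim follows from \eqref{eq:weyl}.
\end{rem}

\subsection{An explicit constant in every dimension}
For the Laplacian, the idea of Section~\ref{sec:general} can be carried out with a small constant, using the ball partition of \cite{CCGGP}.

\begin{prop}\label{prop:explicit}
For every bounded open set $\Omega\subset\R^N$ and every $k\ge1$,
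\[
h_k(\Omega)\le\frac{2+2e}{1-(\pi N)^{-1/2}}\sqrt{\lambda_k(2;\Omega)}\le13\sqrt{\lambda_k(2;\Omega)} .
\]
\end{prop}

\begin{proof}
Let $\lambda:=\lambda_k(2;\Omega)$, and let $f$ be the sum of the squares of the first $k$ orthonormal eigenfunctions. Then $\|f\|_1=k$ and $\|\nabla f\|_1\le2k\sqrt\lambda$. Comparison with the heat kernel of $\R^N$ gives $f\le e^{t\lambda}(4\pi t)^{-N/2}$ for all $t>0$. Take $t=N/(2\lambda)$ and $R:=N/(e\sqrt\lambda)$. Stirling's bound $|B_1|\le(2\pi e/N)^{N/2}(\pi N)^{-1/2}$ then shows that
\begin{equation}\label{eq:mass}
\|f\|_\infty|B_R|\le(\pi N)^{-1/2}.
\end{equation}

Let $z_1,z_2,\dots$ be independent points, uniformly distributed in a ball $U\supset\overline\Omega+B_R$. Put $U_i:=z_i+B_R$ and $Q_i:=U_i\setminus\bigcup_{j<i}U_j$. Almost surely, finitely many of the disjoint sets $Q_i$ cover $\overline\Omega$. Their boundaries lie in the union of the sets $\Gamma_i:=\partial U_i\setminus\bigcup_{j<i}U_j$. The coarea formula for the functions $f\mathbf 1_{Q_i}$ gives
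\[
\sum_{i:\,|\Omega\cap Q_i|>0}h_1(\Omega\cap Q_i)\int_{Q_i}f\,dx\le\|\nabla f\|_1+2\sum_i\int_{\Gamma_i}f\,d\mathcal H^{N-1}.
\]
Fewer than $k$ indices satisfy $h_1(\Omega\cap Q_i)<h_k(\Omega)$. By \eqref{eq:mass}, the left-hand side is therefore at least $k\,h_k(\Omega)\big(1-(\pi N)^{-1/2}\big)$. On the other hand,
\[
\E\sum_i\int_{\Gamma_i}f\,d\mathcal H^{N-1}=\sum_{i\ge1}\Big(1-\frac{|B_R|}{|U|}\Big)^{i-1}\frac{P(B_R)}{|U|}\,k=\frac{Nk}R=ek\sqrt\lambda .
\]
Taking expectations completes the proof.
\end{proof}

\begin{rem}\label{rem:sphere}
The Euclidean setting is essential. The Laplace--Beltrami operator on the unit sphere $\mathbb S^N$ has $\lambda_k=N$ for $k=N+2$. Among $k$ disjoint subsets of $\mathbb S^N$, one has normalized measure at most $1/k$. For the normalized measure and $\|u\|_2=1$, the logarithmic Sobolev inequality $\int u^2\log u^2\le\frac2N\int|\nabla u|^2$ holds \cite{MW}. Arguing as for \eqref{eq:FK}, we get $\LL_k\ge\frac12\lambda_k\log k$.
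\end{rem}

\begin{rem}
We do not know whether $h_k(\Omega)\le e\sqrt{\lambda_k(2;\Omega)}$ holds in every dimension. By Theorem~\ref{thm:B} and Proposition~\ref{prop:explicit}, the best constant valid for all $N$ lies between $e$ and $13$.
\end{rem}

\end{document}
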